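\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}\newcommand{\T}{\mathbf T}
\newcommand{\cR}{\mathcal R}\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf H}\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}
\newcommand{\p}{\partial}\newcommand{\tb}{\widetilde b}
\newcommand{\condD}{{\bf (D)}}

\title{Existence and nonlinear stability of dodecagonal quasipatterns\\ of the Lifshitz--Petrich equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
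We prove that the Lifshitz--Petrich equation, a standard isotropic model for soft quasicrystals, has stationary quasiperiodic solutions with twelvefold symmetry that are nonlinearly stable on the whole plane. To do so, we formulate a diffusive stability condition that makes sense without a Bloch transform. We show that it implies nonlinear stability under localized perturbations, and under possibly unbounded phonon and phason modulations with square-integrable gradient. We then construct dodecagonal quasipatterns that meet the condition. Despite small divisors, the construction requires no exclusion of parameters.
\end{abstract}

\maketitle

\section{Introduction}

We show here that a parabolic equation invariant under all Euclidean motions may have stable quasicrystals. We work with the equation of Lifshitz and Petrich \cite{LP},
\begin{equation}\label{LP}
u_t=-P^2u-W'(u)\,,\qquad P=\frac1h(\Delta+1)(\Delta+q^2)\,,\qquad
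W(u)=-\frac\mu2u^2-\frac\alpha3u^3+\frac14u^4\,,
\end{equation}
where $u(t,x)\in\R$, $x\in\R^2$, $h>0$ and $q,\mu,\alpha$ are real. It is the gradient flow associated with the energy density $e[u]=\frac12(Pu)^2+W(u)$. It was introduced to account for the twelvefold Faraday waves observed in \cite{EF}, and has become a reference model for quasicrystals in soft matter \cite{LD}.

Let $\T^N=(\R/2\pi\Z)^N$ and let $M:\R^2\to\R^N$ be a linear map such that, for some $c,\tau>0$,
\begin{equation}\label{dioph}
|M^{\sf T}n|\geq c\,|n|^{-\tau}\,,\qquad n\in\Z^N\setminus\{0\}\,.
\end{equation}
By a \emph{quasipattern} we mean a stationary solution $x\mapsto U(Mx)$ whose profile $U\in C^\infty(\T^N;\R)$ has linearly independent derivatives $\p_1U,\dots,\p_NU$. Since $M\R^2$ is dense in $\T^N$, each $U(\theta+M\,\cdot)$ is then a stationary solution. Shifts $\theta$ in the range of $M$, the \emph{phonons}, are translations of the plane. The other $N-2$ directions, the \emph{phasons}, come from no symmetry of \eqref{LP}.

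The mathematical literature on quasipatterns is concerned with their existence, which is a small divisor problem \cite{RR}. Solutions up to exponentially small errors were built in \cite{IR10}. Exact ones were obtained by Nash--Moser schemes, for parameters restricted by nonresonance conditions, for Swift--Hohenberg equations \cite{BIS,IR22} and for B\'enard convection \cite{BI}. Time-dependent solutions with quasicrystalline symmetry are studied in \cite{MRRZ}. Stability has been examined by comparing energies of a few candidates \cite{LP,JTZS} or through truncated amplitude equations \cite{ER}. As far as we know, it has remained open whether any such equation has a stationary quasipattern with a noncrystallographic symmetry that is stable on the plane, even linearly.

For periodic patterns, in contrast, a stability theory is available; see \cite{Sch,JNRZ,AdR} in dimension one and the work of Melinand and Rodrigues \cite{MR} in dimension two. We take our guiding idea from \cite{MR}, which builds on \cite{JNRZ}. One measures perturbations modulo a vector of phases of which only the gradient is controlled, at the critical level of localization, and one uses an exact cancellation to remove undifferentiated phases from the problem. However, the two tools that implement this idea in \cite{MR} are missing here. There is no Bloch decomposition with isolated critical eigenvalues, since wave vectors of the pattern are dense in $\R^2$. Moreover, a phason modulation cannot be undone by a change of the variable $x$.

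\subsection{Stability}

Fix a quasipattern and set $\p U=(\p_1U,\dots,\p_NU)$. With $\|\cdot\|$ denoting the $L^2$ norm, the relevant space-modulated distance is
\[
d(u):=\inf\Big\{\|\nabla\phi\|+\|u-U(M\cdot+\phi)\|\ ;\ \phi\in H^1_{\rm loc}(\R^2;\R^N)\Big\}\,.
\]
Linearizing \eqref{LP} gives $v_t=-Lv$, where $L=P^2+W''(U(Mx))$. Our diffusive stability condition asks that $L$ control the linearization of $d$.
\begin{enumerate}
\item[\condD] There is $C$ such that, for any $v\in H^4(\R^2)$, some $\phi\in H^1(\R^2;\R^N)$ satisfies
\[
\|\nabla\phi\|^2+\|v-\phi\cdot\p U(M\cdot)\|^2\leq C\,\langle Lv,v\rangle\,.
\]
\end{enumerate}

\begin{theorem}[Stability]\label{th:stab}
Let $U$ be a quasipattern satisfying \condD. There exist $\varepsilon_0>0$ and $C>0$ such that, if $d(u_0)\leq\varepsilon_0$, the solution to \eqref{LP} starting from $u_0$ satisfies
\[
d(u(t))\leq C\,d(u_0)\,,\qquad t\geq0\,.
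\]
Furthermore, for $t\geq1$ one may write $u(t,x)=U(Mx+\phi(t,x))+r(t,x)$ with
\[
\sup_{t\geq1}\|(\nabla\phi,r)(t)\|_{H^8}\leq C\,d(u_0)\,,\qquad
\lim_{t\to\infty}\|(\nabla\phi,r)(t)\|_{L^\infty}=0\,.
\]
\end{theorem}

Thus, uniformly over balls of a given radius, the solution approaches the family $(U(\theta+M\cdot))_\theta$. The initial phase may be unbounded: small multiples of $\ln\ln(3+|x|^2)$ are allowed. For perturbations in $L^2$, the solution converges to the original pattern at diffusive rates.

\begin{theorem}[Localized perturbations]\label{th:loc}
Let $U$ be a quasipattern satisfying \condD. If $E_0:=\|u_0-U(M\cdot)\|$ is small enough then, for $t\geq1$ and $2\leq p<\infty$,
\[
\|u(t)-U(M\cdot)\|_{L^p}\leq \frac{C_p\,E_0}{t^{\frac12-\frac1p}}\,,\qquad
\|u(t)-U(M\cdot)\|_{L^\infty}\leq C\,E_0\,\Big(\frac{\ln(1+t)}{t}\Big)^{\frac12}\,.
\]
\end{theorem}

\subsection{Dodecagonal quasipatterns}

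We identify $\R^2$ with $\C$ and set
\[
\zeta=e^{i\pi/6}\,,\qquad q=|1+\zeta|=\sqrt{2+\sqrt3}\,,\qquad \Gamma=\Z[\zeta]\,,\qquad
\Lambda=\{\zeta^j,\ (1+\zeta)\zeta^j\ ;\ 0\leq j\leq11\}\,.
\]
The symbol of $P$ vanishes on the union $\Sigma$ of the circles $|k|=1$ and $|k|=q$, which contains $\Lambda$. We take $N=4$ and $M^{\sf T}n=n_1+n_2\zeta+n_3\zeta^2+n_4\zeta^3$. This is a bijection from $\Z^4$ to $\Gamma$, with inverse $k\mapsto n(k)$, and \eqref{dioph} holds by \eqref{dioph12} below. We expand functions on $\T^4$ as $F=\sum_{k\in\Gamma}\widehat F(k)e^{in(k)\cdot\theta}$, and call $F$ \emph{symmetric} if it is real and $\widehat F(\zeta k)=\widehat F(\bar k)=\widehat F(k)$ for all $k$. Then $F(M\cdot)$ has all the symmetries of the regular dodecagon.

\begin{theorem}[Stable quasicrystals]\label{th:exist}
Let $q=\sqrt{2+\sqrt3}$, $\alpha>0$ and
\begin{equation}\label{range}
-\frac{16}{141}<\frac{\mu}{\alpha^2}<\frac{208}{867}\,.
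\end{equation}
There exists $h_0>0$ such that, for every $0<h\leq h_0$, Equation~\eqref{LP} has a quasipattern that satisfies \condD{} and whose profile $U$ is analytic and symmetric, with
\begin{equation}\label{U0}
\|U-U_0\|_{L^\infty}=O(h^2)\,,\qquad U_0:=A\sum_{k\in\Lambda}e^{in(k)\cdot\theta}\,,\qquad
A:=\frac{4\alpha+\sqrt{16\alpha^2+141\mu}}{141}\,.
\end{equation}
In particular, Theorems~\ref{th:stab} and~\ref{th:loc} apply to it.
\end{theorem}

The function $U_0$ is the trial state of \cite{LP}, and $h\to0$ is the limit considered there. It is a near-onset limit, since $h\,u(h^2t,x)$ solves \eqref{LP} with parameters $(1,h^2\mu,h\alpha)$ in place of $(h,\mu,\alpha)$. The range \eqref{range} is exactly the one where the limiting Hessian on the modes of $\Lambda$ is positive transversally to phase shifts. At its left end the branch folds, and at its right end nine eigenvalues change sign.

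Existence and stability are proved together. The coercivity behind \condD{} also inverts the linearized profile equation, with a fixed loss of derivatives, and this is why no value of $h$ needs to be excluded. Running a Newton scheme on a linearization put in divergence form is an idea of Kozlov \cite{Ko} and Moser \cite{Mo}.

\subsection{Perspectives, outline and notation}

$ $

\smallskip\noindent\emph{Perspectives.} Our results are local: we do not claim that the quasipattern is a ground state. Also, Theorem~\ref{th:stab} falls short of the periodic theory of \cite{MR} in two ways. It gives no decay rate, and it does not cover phase sinks and sources, whose gradients lie only in weak $L^2$. Quasipatterns of equations with no gradient structure remain to be studied.

\smallskip\noindent\emph{Outline.} Section~\ref{s:stab} proves Theorems~\ref{th:stab} and~\ref{th:loc}, and Section~\ref{s:dodec} proves Theorem~\ref{th:exist}. Appendix~\ref{s:phase} collects elementary estimates involving phases. Appendix~\ref{s:res} describes the resonances between the two circles.

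\smallskip\noindent\emph{Notation.} On $\T^N$ we set $D=M^{\sf T}\p$, so that $\nabla[F(\theta+Mx)]=(DF)(\theta+Mx)$. Operators such as $\nabla$, $\Delta$ and $P$ act on functions of $\theta$ through $D$. By \eqref{dioph}, $\Delta^{-1}$ is defined on smooth functions with zero mean and loses finitely many derivatives. Profiles solve $\cR(U):=P^2U+W'(U)=0$. The \emph{jet} of a pair $(\phi,r)$ is
\[
\cJ(\phi,r):=\big((\nabla^\gamma\phi)_{1\leq|\gamma|\leq4},\,(\nabla^\gamma r)_{|\gamma|\leq4}\big)\,.
\]
It does not contain $\phi$ itself. Jets of pairs in $C_c^\infty(\R^2)$ are dense among square-integrable jets. Constants may depend on $h$ in Section~\ref{s:stab} and Appendix~\ref{s:phase}, but not in Section~\ref{s:dodec}.

\section{Stability}\label{s:stab}

\subsection{Introducing phases}

We look for the cancellation of undifferentiated phases in the energy rather than in the equation. Write $\Theta=Mx+\phi$ and $z=\cJ(\phi,r)$. Call \emph{density} a polynomial in $z$ whose coefficients are smooth functions of $\Theta\in\T^N$. We write $F\simeq F'$ when $F-F'$ is the sum of a constant, a linear function of $\nabla\phi$ with constant coefficients, and the divergence of a vector of densities. Such terms do not contribute to variations, either under compactly supported perturbations on $\R^2$ or on $\T^N$ (where $\Theta=\theta+\phi(\theta)$).

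\begin{lemma}\label{l:cancel}
Let $U\in C^\infty(\T^N;\R)$ be arbitrary and $\cR=\cR(U)$. Then $\cR\,\p U$ has zero mean and, with $g:=-\Delta^{-1}(\cR\,\p U)$,
\begin{equation}\label{cancel}
e[U(\Theta)+r]\simeq Dg(\Theta):\nabla\phi+\cR(\Theta)\,r+G(\Theta,z)\,,
\end{equation}
where the density $G$ has no term of degree $0$ or $1$. Its quadratic part is $\frac12b_U(\Theta)(z,z)$, with
\begin{equation}\label{b}
b_U(z,z)=\big(Pr+[P,\phi]\cdot\p U\big)^2+W''(U)\,r^2+b_U'(z,z)\,.
\end{equation}
Here $[P,\phi]\cdot\p U$ is the Leibniz expansion of $P(\phi\cdot\p U)-\phi\cdot P\p U$, and each monomial of $b'_U$ contains a derivative of $\phi$. Moreover, as $h\to0$,
\begin{enumerate}
\item the coefficients of $b_U$ are linear combinations, with factors $O(h^{-2})$, of functions obtained from $U$ by a fixed finite sequence of products, derivatives, averages and applications of $\Delta^{-1}$;
\item those of $b_U'$ stay bounded if $U$ and $h^{-1}PU$ stay bounded in $C^m$, for a fixed large $m$.
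\end{enumerate}
\end{lemma}

\begin{proof}
By the chain rule,
\[
P(U(\Theta)+r)=(PU)(\Theta)+\big(Pr+[P,\phi]\cdot\p U\big)+h^{-1}Y\,,
\]
where each monomial of $Y$ contains at least two derivatives of $\phi$ as factors. Hence $e[U(\Theta)+r]$ is a density whose quadratic part has the announced form. Under the assumption of (2), its terms of degree $0$ and $1$ have bounded coefficients, and so does $h^{-1}(PU)Y$. We transform the terms of degree $0$ and $1$ using
\begin{equation}\label{chain}
(D_jF)(\Theta)=\nabla_j[F(\Theta)]-\p F(\Theta)\cdot\nabla_j\phi\,.
\end{equation}
The term of degree $0$ is a constant plus some $(D\cdot F)(\Theta)$, so it is equivalent to a term of degree $1$. Next, if $y$ and $\nabla_jy$ are entries of $z$,
\[
F(\Theta)\nabla_jy\simeq-(D_jF)(\Theta)\,y-(\p F(\Theta)\cdot\nabla_j\phi)\,y\,.
\]
Up to contributions to $b_U'$, this reduces the linear part to some $T(\Theta):\nabla\phi+\varrho(\Theta)r$. Computing the first variation of the energy at each $U(\theta+M\cdot)$ gives $\varrho=\cR$ and $-D\cdot T=\cR\,\p U$.

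Split the $n$th Fourier coefficient of each $T_j$ along $M^{\sf T}n$ and its orthogonal. By \eqref{dioph} this yields $T=\overline T+Dg+D^\perp\tilde g$, with $\overline T$ constant and $\tilde g$ smooth. Finally $\nabla^\perp[\tilde g_j(\Theta)]\cdot\nabla\phi_j$ is a divergence, so that \eqref{chain} gives
\[
D^\perp\tilde g(\Theta):\nabla\phi\simeq-\sum_{j,l}\p_l\tilde g_j(\Theta)\,\nabla^\perp\phi_l\cdot\nabla\phi_j\,,
\]
a last contribution to $b_U'$. Claims (1) and (2) follow from the construction.
\end{proof}

We use two consequences. First, expand \eqref{cancel} to second order in $(\phi,r)$. With $v=\phi\cdot\p U+r$ and $L_U=P^2+W''(U)$, we obtain
\begin{equation}\label{second}
\langle L_Uv,v\rangle=\int b_U(z,z)+\int\Big(2(\phi\cdot\p Dg):\nabla\phi+2(\phi\cdot\p\cR)\,r-\cR\,\p^2U(\phi,\phi)\Big)\,.
\end{equation}
This holds on $\T^N$, and on $\R^2$ for pairs in $H^4$, with coefficients evaluated at $\theta+Mx$. The last integral vanishes when $\cR=0$.

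Second, suppose that $\cR=0$. When $(\nabla\phi,r)\in H^8(\R^2)$, set $\cE(\phi,r):=\int_{\R^2}G(\Theta,z)$ and $u=U(\Theta)+r$. Then
\begin{equation}\label{first}
\frac{d}{d\lambda}\Big|_{\lambda=0}\cE(\phi+\lambda\psi,r+\lambda s)
=\big\langle P^2u+W'(u),\ \psi\cdot\p U(\Theta)+s\big\rangle
\end{equation}
for compactly supported $(\psi,s)$, hence by density for $(\psi,s)\in H^9\times H^8$.

\subsection{Linear estimates}

In the rest of the section $U$ is a quasipattern satisfying \condD, and $b=b_U$. The splitting $u=U(\Theta)+r$ is redundant. We normalize it by
\begin{equation}\label{gauge}
\Delta\phi+r\,\p U(\Theta)=0\,.
\end{equation}
Accordingly, define the linear map $\pi(\theta)$ by
\[
\pi(\theta+Mx)\,\cJ(\phi,r)=\big(\nabla^\gamma(\Delta\phi+r\,\p U(\theta+Mx))\big)_{|\gamma|\leq2}\,,
\]
and set $\tb(\theta)(z,z):=b(\theta)(z,z)+|\pi(\theta)z|^2$. We identify quadratic forms with symmetric matrices. By \eqref{chain},
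\begin{equation}\label{pen}
\text{\eqref{gauge} and }\|z\|_{L^\infty}\leq1\quad\text{imply}\quad|\pi(\Theta)z|\lesssim|z|^2\,.
\end{equation}
We also use the operator $\cM_\Theta:=-\Delta+(\p U\otimes\p U)(\Theta)$, which is inverted in Lemma~\ref{l:osc}, and we write $\cM$ when $\Theta=Mx$.

\begin{lemma}\label{l:frozen}
For $v\in H^4(\R^2)$, the functions $\phi=\cM^{-1}(v\,\p U)$ and $r=v-\phi\cdot\p U$ satisfy
\begin{equation}\label{split}
\|\phi\|+\|r\|\lesssim\|v\|\,,\qquad\|\cJ(\phi,r)\|^2\lesssim\langle Lv,v\rangle\,.
\end{equation}
Moreover there is $c_0>0$ such that $\int\tb(\theta+Mx)(z,z)\,dx\geq2c_0\|z\|^2$ for all $\theta$ and all square-integrable jets $z$.
\end{lemma}

\begin{proof}
The first bound is clear. Since $\phi$ minimizes the left-hand side of \condD, we have $\|\nabla\phi\|^2+\|r\|^2\lesssim\langle Lv,v\rangle$. From $\Delta\phi=-r\,\p U$ we get $\|\nabla\phi\|_{H^3}\lesssim\|\nabla\phi\|+\|r\|_{H^2}$. From \eqref{b} and \eqref{second} we get $\|r\|_{H^4}^2\lesssim\langle Lv,v\rangle+\|\nabla\phi\|_{H^3}^2+\|r\|^2$. Interpolation concludes the proof of \eqref{split}.

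Now let $z=\cJ(\psi,s)$ with $(\psi,s)\in C_c^\infty$, and apply \eqref{split} to $v=\psi\cdot\p U+s$. Then $\cM(\phi-\psi)=\Delta\psi+s\,\p U$, so that $\|\phi-\psi\|_{H^4}\lesssim\|\pi z\|$. Therefore $\|z\|^2\lesssim\langle Lv,v\rangle+\|\pi z\|^2$, which is the claim for $\theta=0$. The general case follows by translation and density of $M\R^2$.
\end{proof}

Since phases may be large, we need the same bound with coefficients evaluated at $\Theta(x)$. This step replaces the change of variables of the periodic theory. Freezing coefficients is not enough, because it creates errors involving the undifferentiated phase. We treat long waves separately, with correctors, as in homogenization theory \cite{Ko,GMT}.

\begin{proposition}\label{p:mod}
If $\delta:=\|\nabla(\Theta-M\cdot)\|_{W^{3,\infty}}$ is small enough, then all square-integrable jets $z$ satisfy
\[
\int_{\R^2}\tb(\Theta(x))(z,z)\,dx\geq\frac{c_0}2\|z\|^2\,.
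\]
\end{proposition}

\begin{proof}
Set $\beta=\tb-c_0{\rm Id}$, which is still coercive along each $\theta+Mx$.

\emph{Freezing coefficients.} Let $\chi_y(x)=R^{-1}\chi((x-y)/R)$, with $\chi\in C_c^\infty$ and $\|\chi\|=1$. For $z=\cJ(\psi,s)$ with $(\psi,s)\in H^4$, write
\[
\int\beta(\Theta)(z,z)\,dx=\iint\beta(\Theta)(\chi_yz,\chi_yz)\,dx\,dy\,.
\]
Replacing $\Theta(x)$ with $\Theta(y)+M(x-y)$ costs $O(\delta R)\|z\|^2$. Replacing $\chi_yz$ with $\cJ(\chi_y\psi,\chi_ys)$ costs $O(R^{-1})(\|z\|+\|\psi\|)^2$. What remains is nonnegative, so that, with $R=\delta^{-1/2}$,
\begin{equation}\label{IMS}
\int\beta(\Theta)(z,z)\geq-C\delta^{\frac12}(\|z\|+\|\psi\|)^2\,.
\end{equation}

\emph{Correctors.} Given a smooth pair on $\T^N$, evaluate it at $\theta+Mx$, multiply it by $\chi_0$, apply coercivity, integrate in $\theta$ and let $R\to\infty$. This shows that $\beta$ is coercive on the closure of jets in $L^2(\T^N)$. The orthogonal projector $\Pi$ on that space commutes with translations.

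Identify a constant matrix $F$ with the vector $z$ whose entry $\nabla\phi$ is $F$ and whose other entries vanish, and set $Z_F:=-(\Pi\beta\Pi)^{-1}\Pi\beta F$. Translating $\beta$ in this formula shows that $\theta\mapsto Z_F(\cdot+\theta)$ is smooth with values in $L^2$. Thus $Z_F$ is smooth. By \eqref{dioph} it is the jet of a smooth pair $(\psi_F,s_F)$, linear in $F$. By construction $Y_F:=\beta(F+Z_F)$ satisfies $\cJ^*Y_F=0$ on $\T^N$, where $\cJ^*$ is the formal adjoint of $\cJ$.

\emph{Separation of scales.} Let $z=\cJ(\psi,s)$ with $(\psi,s)\in C_c^\infty$ and $\|z\|=1$. Given $0<\rho<1$, let $\psi_<$ be the sharp Fourier truncation of $\psi$ to $|\xi|\leq\rho$. Set $\psi_>=\psi-\psi_<$ and $F(x)=\nabla\psi_<(x)$. Then $\|\nabla^jF\|\lesssim\rho^j$ and $\|\psi_>\|\leq\rho^{-1}$. Split $z=z^\flat+z^\sharp$, where
\[
z^\flat=\cJ\big(\psi_<+\psi_F(\Theta),\,s_F(\Theta)\big)\,,\qquad
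z^\sharp=\cJ\big(\psi_>-\psi_F(\Theta),\,s-s_F(\Theta)\big)\,.
\]
In $L^2$ we have $z^\flat=F+Z_F(\Theta)+O(\rho+\delta)$ and $z^\sharp=O(1)$. There are three contributions to estimate.

By \eqref{IMS}, $\int\beta(\Theta)(z^\sharp,z^\sharp)\geq-C\delta^{1/2}\rho^{-2}$.

By \eqref{osc}, $\int\beta(\Theta)(z^\flat,z^\flat)=\int\overline\beta(F,F)+O(\rho+\delta)$, for a constant quadratic form $\overline\beta$ that does not depend on $\Theta$. The same formula holds with $Mx$ in place of $\Theta$, and its left-hand side is then nonnegative. Hence this contribution is at least $-C(\rho+\delta)$.

Up to $O(\rho+\delta)$, the cross term is the integral of $\cJ^*[Y_{F(x)}(\Theta(x))]$ against the pair defining $z^\sharp$. Expand $\cJ^*$ using \eqref{chain}. The terms with no derivative of $F$ or of $\Theta-Mx$ cancel, since $\cJ^*Y_F=0$. Those with a derivative of $\Theta-Mx$ contribute $O(\delta/\rho)$. All others contribute $O(\rho)$, except possibly those of the form $\int a(\Theta)(\nabla F,\psi_>)$, with $a$ smooth on $\T^N$. In these, the mean of $a$ contributes nothing, because $F$ and $\psi_>$ have disjoint spectra, and the rest is $O(\rho+\delta)$ by \eqref{osc}.

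Choosing first $\rho$ and then $\delta$ small, we obtain $\int\beta(\Theta)(z,z)\geq-c_0/2$.
\end{proof}

\subsection{Nonlinear stability: proof of Theorem~\ref{th:stab}}

If $d(u_0)=0$, then $u_0=U(\theta+M\cdot)$ for some $\theta$, by compactness of $\T^N$, and there is nothing to prove. Otherwise pick $\phi_0$ with $d_0:=\|\nabla\phi_0\|+\|u_0-U(M\cdot+\phi_0)\|\leq2d(u_0)$. Let $\tilde d(t)\geq d(u(t))$ be the infimum defining $d(u(t))$, restricted to $\phi\in\phi_0+H^1$. By Lemma~\ref{l:smooth}, $\tilde d(t)\lesssim d_0$ for $t\leq1$.

For $t\geq1$, consider the splittings $u(t)=U(\Theta)+r$ with $\phi\in\phi_0+H^1$ and $(\nabla\phi,r)\in H^8$; they exist by Lemma~\ref{l:smooth}. Two such phases differ by an element of $H^9$. Along the segment joining them, with $u(t)$ fixed, \eqref{first} shows that $\cE$ is constant. We call its value $\cE(t)$. Using \eqref{first} with $\psi=0$ gives
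\begin{equation}\label{diss}
\cE'(t)=-\|u_t(t)\|^2\,.
\end{equation}

There is $\varepsilon_1>0$ such that, whenever $\tilde d(t-1)\leq\varepsilon_1$, Lemma~\ref{l:smooth} provides a splitting of $u(t)$ that satisfies \eqref{gauge} and
\begin{equation}\label{H8}
\|(\nabla\phi,r)(t)\|_{H^8}\lesssim\tilde d(t-1)\,.
\end{equation}
By \eqref{pen}, its jet satisfies $\cE(t)=\frac12\int\tb(\Theta)(z,z)+O(\|z\|_{L^\infty}\|z\|^2)$. If $\varepsilon_1$ is small, Proposition~\ref{p:mod} then yields
\[
\tilde d(t)^2\lesssim\|z\|^2\lesssim\cE(t)\lesssim\tilde d(t-1)^2\,.
\]
Since $\cE(t)\leq\cE(1)\lesssim d_0^2$, we find that $\tilde d(t-1)\leq\varepsilon_1$ implies $\tilde d(t)\leq Cd_0$, with $C$ independent of $t$. When $d_0$ is small, induction gives $\tilde d(t)\leq Cd_0$ for all $t$. With \eqref{H8}, this proves both bounds of the theorem.

We turn to convergence. Since $\cE\geq0$, \eqref{diss} shows that $\|u_t\|^2$ is integrable on $[1,\infty)$. Since $W''$ is bounded from below, $\frac d{dt}\|u_t\|^2\leq C\|u_t\|^2$. Hence $\|u_t(t)\|\to0$.

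Suppose that $|z(t_j,x_j)|\geq\eta>0$ with $t_j\to\infty$. Translate by $x_j$, reduce $\Theta(t_j,x_j)$ modulo $2\pi\Z^N$, and extract a limit in $C^4_{\rm loc}$. We obtain a \emph{stationary} solution $U(\Theta)+r$ such that \eqref{gauge} holds, $\|(\nabla\phi,r)\|_{H^8}\lesssim d_0$ and $z(0)\neq0$. We rule this out with the perturbation argument of Meyers \cite{Me}.

Let $2<p\leq4$, and let $z'=\cJ(\psi,s)$ with $(\psi,s)$ in the Schwartz class. By \eqref{first}, \eqref{pen} and the Sobolev inequality $\|\psi\|_{L^{2p/(p-2)}}\leq C_p\|\nabla\psi\|_{L^{p'}}$,
\begin{equation}\label{weak}
\Big|\int\tb(\Theta)(z,z')\Big|\lesssim\int|z|^2(|z'|+|\psi|)
\leq C_p\,(\|z\|_{L^\infty}+\|z\|)\,\|z\|_{L^p}\|z'\|_{L^{p'}}\,.
\end{equation}
Let now $\Pi$ be the orthogonal projector on jets in $L^2(\R^2)$. Its symbol is made of the projectors on the vectors $((i\xi)^\gamma)_{1\leq|\gamma|\leq4}$ and $((i\xi)^\gamma)_{|\gamma|\leq4}$. By the Mikhlin theorem, $\Pi$ is bounded on $L^m$ for $1<m<\infty$. It maps Schwartz functions whose spectrum avoids the origin, which are dense in $L^{p'}$, to jets of Schwartz pairs. So \eqref{weak} gives $\|\Pi\tb(\Theta)z\|_{L^p}\leq C_p\,d_0\|z\|_{L^p}$.

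For a small fixed $\kappa>0$, Proposition~\ref{p:mod} shows that $\cT=\Pi-\kappa\Pi\tb(\Theta)\Pi$ has norm at most $1-\kappa c_0/2$ on $L^2$. It is bounded on $L^4$ uniformly in $\Theta$. By interpolation its norm on $L^p$ is at most $1-\kappa c_0/4$, for some $p>2$ independent of $\Theta$. Since $z\in L^2\cap L^\infty$ and $z=\cT z+\kappa\Pi\tb(\Theta)z$, we conclude that $z=0$ when $d_0$ is small. This contradiction ends the proof.\qed

\subsection{More localized perturbations: proof of Theorem~\ref{th:loc}}

The function $v=u-U(M\cdot)$ solves $v_t=-Lv-\frac12W'''(U)v^2-v^3$. Set $Q=\langle Lv,v\rangle$ and split $v=\phi\cdot\p U+r$ as in \eqref{split}. Ladyzhenskaya's inequality gives $\|\phi\|_{L^4}^2+\|r\|_{L^4}^2\lesssim\|v\|Q^{1/2}$. Differentiating $\cR(U)=0$ twice shows that
\[
\int_{\T^N}W'''(U)\,\p_jU\,\p_lU\,\p_mU=-\langle L_U\p_j\p_lU,\p_mU\rangle=0\,.
\]
Thus \eqref{osc} applies, with $\delta=0$, to the part of $\int W'''(U)v^3$ that is cubic in $\phi$. Therefore
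\[
\Big|\int W'''(U)v^3\Big|\lesssim(\|\nabla\phi\|+\|r\|)(\|\phi\|_{L^4}^2+\|r\|_{L^4}^2)\lesssim\|v\|\,Q\,,
\qquad\int v^4\lesssim\|v\|^2Q\,.
\]
If $E_0$ is small, it follows that $\frac d{dt}\|v\|^2\leq-Q$ for all $t>0$. It also follows that the nonincreasing quantity $\frac12Q+\int(\frac16W'''(U)v^3+\frac14v^4)$ is comparable to $Q$. Hence $tQ(t)\lesssim\int_0^tQ\leq E_0^2$, so that
\[
\|\phi\|\lesssim E_0\,,\qquad\|\nabla\phi\|_{H^3}+\|r\|_{H^4}\lesssim E_0\,t^{-1/2}\,.
\]
The $L^p$ bounds follow from the Gagliardo--Nirenberg inequality. The $L^\infty$ bound follows by splitting $\int|\widehat\phi|$ at $|\xi|=t^{-1/2}$ and $|\xi|=1$.\qed

\section{Dodecagonal quasipatterns}\label{s:dodec}

We now work under the assumptions of Theorem~\ref{th:exist}. Let $k^*$ be the image of $k\in\Gamma$ under the automorphism $\zeta\mapsto\zeta^5$, and set $[k]:=|k|+|k^*|$. This is a norm in $n(k)$, invariant under $k\mapsto\zeta k$ and $k\mapsto\bar k$. The algebraic norm $|k|^2|k^*|^2$ is an integer, so that
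\begin{equation}\label{dioph12}
|k|\geq[k]^{-1}\,,\qquad k\in\Gamma\setminus\{0\}\,.
\end{equation}
Set $V:=W''(U_0)$, a trigonometric polynomial. The following facts are proved in Appendix~\ref{s:res}.

\begin{proposition}\label{p:res}
\begin{enumerate}
\item $\Gamma\cap\Sigma=\Lambda$, and the Fourier coefficients of $W'(U_0)$ vanish on $\Lambda$.
\item The matrix $\bH=(\widehat V(k-k'))_{k,k'\in\Lambda}$ is positive semidefinite, and its kernel is $\{(n(k)\cdot\varphi)_{k\in\Lambda}\,;\,\varphi\in\C^4\}$.
\item For every $k\in\Sigma\setminus\Lambda$,
\[
\sum_{K\in\Gamma\setminus\{0\},\ k+K\in\Sigma}|\widehat V(K)|<\widehat V(0)\,.
\]
\end{enumerate}
\end{proposition}

The third point concerns critical modes that do not belong to the module $\Gamma$. They are absent from the profile equation, but present in perturbations on the plane.

\subsection{Linear estimates}

We argue at once on $\R^2$, with coefficients evaluated at $Mx$, and on $\T^4$, where frequencies lie in $\Gamma\subset\R^2$ and integrals in frequency are sums. Functions are complex-valued, and real quadratic forms are extended as Hermitian forms. Call a pair $(\phi,r)$ \emph{admissible} if $\widehat\phi$ vanishes outside the ball $B(0,h)$ and $\widehat r$ vanishes on the four balls $B(\zeta^j,h)$, $0\leq j\leq3$.

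\begin{proposition}\label{p:coer}
Let $U$ be real, with $h^{-2}(U-U_0)$ bounded in $C^\nu(\T^4)$ for a fixed large $\nu$. If $h$ is small enough, jets $z$ of admissible pairs satisfy
\[
\int b_U(z,z)\gtrsim\cN^2:=h^{-2}\|\nabla\phi\|^2+\|r\|^2+\|Pr\|^2\gtrsim\|z\|^2\,.
\]
\end{proposition}

\begin{proof}
In $L^2$, the entries of $z$ are $O(h\cN)$ for derivatives of $\phi$ and $O(\cN)$ for those of $r$. Since $PU_0=0$, Lemma~\ref{l:cancel} gives
\[
\int b_U(z,z)=\|P(\phi\cdot\p U_0+r)\|^2+\langle Vr,r\rangle+O(h\cN^2)\,.
\]
Let $\varpi(k)=(1-|k|^2)(q^2-|k|^2)$ be the symbol of $hP$. We claim that, for some $\delta>0$,
\begin{equation}\label{ell}
\sum_{k\in\Lambda}\frac{\varpi(k+\xi)^2}{|\xi|^2}|y_k|^2+\langle\bH y,y\rangle\gtrsim|y|^2\,,
\qquad0<|\xi|<\delta\,,\quad y\in\C^\Lambda\,.
\end{equation}
When $\xi\to0$ in a direction $\omega$, the ratio $\varpi(k+\xi)/|\xi|$ tends to a nonzero multiple of $k\cdot\omega$, uniformly in $\omega$. If the limiting form vanishes at $y$, then $y_k=n(k)\cdot\varphi$ for some $\varphi$, and $y_k=0$ except for at most one pair $\pm k$. In particular $y$ vanishes at four consecutive powers of $\zeta$. These form a basis of $\Gamma$, so $y=0$. The claim follows by compactness.

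Decrease $\delta$ so that the balls $B(k,\delta)$, $k\in\Lambda$, are disjoint, and so that each point of $(\Lambda+\operatorname{supp}\widehat V)\setminus\Lambda$ is at distance more than $2\delta$ from $\Sigma$. This is possible by Proposition~\ref{p:res}(1). Let $\Omega_1$ be the union of these balls. Given $\delta'\leq\delta$, let $\Omega_2$ be the set of points outside $\Omega_1$ at distance at most $\delta'$ from $\Sigma$, and let $\Omega_3$ be the rest of the plane. Split $r=r_1+r_2+r_3$ accordingly in frequency. For $h<\delta$, the spectrum of $\phi\cdot\p U_0$ lies in $\Omega_1$.

Our choice of $\delta$ ensures $\langle Vr_1,r_2\rangle=0$. The support of $\widehat V$ is finite and $\Sigma\setminus\Omega_1$ is compact. So Proposition~\ref{p:res}(3) allows us to fix $\delta'$ such that
\[
\sup_{k\in\Omega_2}\ \sum_{K\neq0,\ k+K\in\Omega_2}|\widehat V(K)|<\widehat V(0)\,.
\]
The Schur test then gives $\langle Vr_2,r_2\rangle\geq c\|r_2\|^2$. Moreover $\|r_3\|\lesssim h\|Pr\|\leq h\cN$. Set
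\[
\rho(\xi)=(\widehat r(k+\xi))_{k\in\Lambda}\,,\qquad y(\xi)=\rho(\xi)+\big(iA\,n(k)\cdot\widehat\phi(\xi)\big)_{k\in\Lambda}\,.
\]
Since $\bH y=\bH\rho$, we arrive at
\[
\int b_U(z,z)\geq\int_{|\xi|<\delta}\Big(\sum_{k\in\Lambda}\frac{\varpi(k+\xi)^2}{h^2}|y_k|^2+\langle\bH y,y\rangle\Big)d\xi
+\|P(r_2+r_3)\|^2+c\|r_2+r_3\|^2-Ch\cN^2.
\]
It remains to check that the integrand controls
\[
h^{-2}|\xi|^2|\widehat\phi|^2+|\rho|^2+h^{-2}\sum_{k\in\Lambda}\varpi(k+\xi)^2|\rho_k|^2\,.
\]
When $|\xi|\geq h$, we have $\widehat\phi=0$ and $y=\rho$, so this follows from \eqref{ell}. When $|\xi|<h$, the vector $\rho$ vanishes at $1,\zeta,\zeta^2,\zeta^3$, and thus lies in a fixed complement of $\ker\bH$. The integrand then controls $|\rho|^2$, which dominates the last sum. By \eqref{ell} it also controls $h^{-2}|\xi|^2|y|^2$, hence $h^{-2}|\xi|^2|\widehat\phi|^2$.
\end{proof}

On $\T^4$ we use the norms
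\[
|F|_{\sigma,m}=\sum_k(1+[k])^me^{\sigma[k]}|\widehat F(k)|\,,\qquad|F|_\sigma=|F|_{\sigma,0}\,,\qquad
\|F\|_\sigma^2=\sum_ke^{2\sigma[k]}|\widehat F(k)|^2\,.
\]
For $\sigma\geq0$, the first ones are algebra norms and $\|FF'\|_{\pm\sigma}\leq|F|_\sigma\|F'\|_{\pm\sigma}$.

\begin{lemma}\label{l:split}
Let $0\leq\sigma\leq1$, and let $h$ and $|U-U_0|_{\sigma,1}$ be small. Then every $v$ is uniquely written as $\phi\cdot\p U+r$ with $(\phi,r)$ admissible. The map $v\mapsto(\phi,r)$ is uniformly bounded on $L^2(\R^2)$, and for the norms $\|\cdot\|_{\sigma'}$ with $|\sigma'|\leq\sigma$.
\end{lemma}

\begin{proof}
Define $\ell v$ by $\widehat{\ell v}(\xi)=(iA)^{-1}\mathbf 1_{|\xi|<h}\,(\widehat v(\zeta^j+\xi))_{0\leq j\leq3}$. We must solve $\ell(\phi\cdot\p U)=\ell v$. When $\widehat\phi$ vanishes outside $B(0,h)$, we have $\ell(\phi\cdot\p U_0)=\phi$. A Neumann series concludes.
\end{proof}

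\subsection{Profile equation: proof of Theorem~\ref{th:exist}}

We first build approximate profiles $U^J=\sum_{j=0}^Jh^{2j}U_j$, where the $U_j$ are symmetric trigonometric polynomials independent of $h$. Identifying powers of $h$ in $\cR(U)=0$ gives
\[
(hP)^2U_1=-W'(U_0)\,,\qquad(hP)^2U_{j+1}=-VU_j+F_j(U_0,\dots,U_{j-1})\,,\quad j\geq1\,,
\]
with $F_j$ polynomial. By Proposition~\ref{p:res}(1), each equation is solvable when the Fourier coefficients of its right-hand side vanish on $\Lambda$, and this holds for the first one. For $j\geq1$ we enforce it by choosing the coefficients of $U_j$ on $\Lambda$. This is possible because $\ker\bH$ consists of odd vectors, so that $\bH$ is invertible on symmetric ones. Hence $|\cR(U^J)|_1=O(h^{2J})$.

By Lemma~\ref{l:cancel}(1) and \eqref{dioph12}, we may fix $\nu\geq8$ such that Proposition~\ref{p:coer} holds and
\begin{equation}\label{lip}
|b_U-b_{U'}|_\sigma\lesssim h^{-2}|U-U'|_{\sigma,\nu}
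\end{equation}
for $0\leq\sigma\leq1$ and $U$, $U'$ bounded for $|\cdot|_{\sigma,\nu}$.

\begin{lemma}\label{l:newton}
There is an absolute constant $\kappa$ such that, for any $J\geq1$, the following holds for some $C$ and all small $h$. Let $0<\delta<\sigma\leq h^3$, and let $U$ be symmetric, with $|U-U^J|_{\sigma,\nu}\leq h^3$ and $\eta:=C\delta^{-\kappa}|\cR(U)|_\sigma\leq1$. Then there is a symmetric $v$ such that
\[
|v|_{\sigma-\delta,\nu}\leq\eta\,,\qquad|\cR(U+v)|_{\sigma-\delta}\leq\eta\,|\cR(U)|_\sigma\,.
\]
\end{lemma}

\begin{proof}
Derivatives, $\Delta^{-1}$ and the passage from $\|\cdot\|_\sigma$ to $|\cdot|_\sigma$ each cost a fixed power of $\delta^{-1}$, provided that $\sigma$ is decreased by a fixed fraction of $\delta$. We write $\delta^{-*}$ for such powers, and $\cR=\cR(U)$.

Let $\Pi$ be the orthogonal projector on the closure in $L^2(\T^4)$ of jets of admissible pairs. It is a Fourier multiplier. By Proposition~\ref{p:coer}, $\Pi b_{U^J}\Pi$ has a uniformly bounded inverse on the range of $\Pi$. The matrix $b_{U^J}$ is a trigonometric polynomial of fixed degree and size $O(h^{-2})$. Conjugating it by the weight $e^{\sigma'[k]}$, $0\leq\sigma'\leq\sigma$, thus changes it by $O(h^{-2}\sigma)=O(h)$ in operator norm. By \eqref{lip}, $|b_U-b_{U^J}|_\sigma=O(h)$ as well. Therefore $(\Pi b_U\Pi)^{-1}$ is uniformly bounded for each $\|\cdot\|_{\sigma'}$.

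Consequently there is an admissible pair $(\phi,r)$, with $\phi$ of zero mean, such that all smooth admissible pairs $(\psi,s)$ satisfy
\[
\int b_U\big(\cJ(\phi,r),\cJ(\psi,s)\big)=-\langle Dg,D\psi\rangle-\langle\cR,s\rangle=-\langle\cR,\psi\cdot\p U+s\rangle\,,
\]
with $g$ as in Lemma~\ref{l:cancel}. Recovering $\phi$ from $D\phi$ through \eqref{dioph12}, we get
\[
|(\phi,r)|_{\sigma-\delta/3,\nu}\lesssim\delta^{-*}|\cR|_\sigma\,.
\]
Set $v=\phi\cdot\p U+r$. Polarizing \eqref{second} and integrating by parts once yields
\[
\langle L_Uv+\cR,\psi\cdot\p U+s\rangle=\langle f_1,\psi\rangle+\langle f_2,s\rangle\,,\qquad
\|(f_1,f_2)\|_{\sigma'}\lesssim\delta^{-*}|\cR|_\sigma^2\,,
\]
where $\sigma'=\sigma-2\delta/3$. By Lemma~\ref{l:split}, any trigonometric polynomial $w$ equals $\psi\cdot\p U+s$ for a smooth admissible pair with $\|(\psi,s)\|_{-\sigma'}\lesssim\|w\|_{-\sigma'}$. By duality, $\|L_Uv+\cR\|_{\sigma'}\lesssim\delta^{-*}|\cR|_\sigma^2$.

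Since $U$ and $\cR$ are symmetric, our bounds on $v$ and $L_Uv+\cR$ survive if we take the real part of $v$ and average it over the dihedral group. We conclude with $\cR(U+v)=L_Uv+\cR+\frac12W'''(U)v^2+v^3$.
\end{proof}

Choose $J$ with $2J\geq3\kappa+4$. Starting from $U^J$ and $\sigma=h^3$, apply the lemma repeatedly with $\delta_m=2^{-m-2}h^3$, $m\geq0$. The successive values of $\eta$ satisfy $\eta_0=O(h^4)$ and $\eta_{m+1}\leq2^\kappa\eta_m^2$. For small $h$ their sum is at most $h^3$, so that the assumptions of the lemma hold at each step. The iterates converge to a symmetric $U$ with $\cR(U)=0$ and $|U-U^J|_{h^3/2,\nu}\leq h^3$.

In particular $U$ is analytic and $|U-U_0|_{0,\nu}=O(h^2)$. This gives \eqref{U0} and the independence of the $\p_jU$. Finally, split a real $v\in H^4(\R^2)$ as in Lemma~\ref{l:split}. By \eqref{second} and Proposition~\ref{p:coer}, $\langle Lv,v\rangle\gtrsim\|\nabla\phi\|^2+\|r\|^2$. Taking real parts gives \condD.\qed

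\appendix

\section{Phase related estimates}\label{s:phase}

Throughout this appendix, $U$ is a quasipattern.

\begin{lemma}\label{l:osc}
Let $\|\nabla(\Theta-M\cdot)\|_{L^\infty}\leq\delta$. If $a\in C^\infty(\T^N)$ has zero mean, then
\begin{equation}\label{osc}
\Big|\int_{\R^2}a(\Theta)f\Big|\leq C_a\big(\|\nabla f\|_{L^1}+\delta\|f\|_{L^1}\big)\,,\qquad f\in W^{1,1}\,.
\end{equation}
If $\delta$ is small and $\nabla\Theta$ is bounded in $W^{m,\infty}$, then $\cM_\Theta:H^{m+2}\to H^m$ has a uniformly bounded inverse.
\end{lemma}

\begin{proof}
For \eqref{osc}, write $a=D\cdot D\Delta^{-1}a$, use \eqref{chain} and integrate by parts. The mean of $\p U\otimes\p U$ is positive definite, so \eqref{osc} gives
\[
\|\psi\cdot\p U(\Theta)\|^2\geq(c-C\delta)\|\psi\|^2-C\|\psi\|\|\nabla\psi\|\,.
\]
Hence $\cM_\Theta$ is coercive on $H^1$, and elliptic regularity concludes.
\end{proof}

\begin{lemma}\label{l:smooth}
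Let $d_0:=\|\nabla\phi_0\|+\|u_0-U(M\cdot+\phi_0)\|$ be finite. Then \eqref{LP} has a unique global mild solution $u\in u_0+C^0(\R_+;L^2)$ with $t^{1/8}\|u(t)\|_{L^\infty}$ locally bounded, and $u_t\in C^0((0,\infty);H^m)$ for all $m$. If $d_0$ is small, then $\|u(t)-u_0\|\lesssim d_0$ for $t\leq1$, and $u(1)=U(\Theta)+r$ for a pair satisfying \eqref{gauge}, $\phi\in\phi_0+H^1$ and $\|(\nabla\phi,r)\|_{H^8}\lesssim d_0$.
\end{lemma}

\begin{proof}
Let $\phi_1$ be the convolution of $\phi_0$ with a fixed mollifier. Then $\|\phi_1-\phi_0\|_{H^1}+\|\nabla\phi_1\|_{H^m}\leq C_md_0$. Set $\Theta_1=Mx+\phi_1$ and $u_1=U(\Theta_1)$. The function $f=P^2u_1+W'(u_1)$ is a polynomial in derivatives of $\phi_1$, with coefficients smooth in $\Theta_1$ and no constant term. So $f\in H^m$ for all $m$, with norm $O(d_0)$ if $d_0\leq1$. The difference $v=u-u_1$ solves
\[
v_t+P^2v=-f-\big(W'(u_1+v)-W'(u_1)\big)\,,\qquad\|v(0)\|\lesssim d_0\,.
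\]
For $t\leq1$, $e^{-tP^2}$ maps $L^2$ to $L^\infty$ with norm $O(t^{-1/8})$ and to $H^m$ with norm $O(t^{-m/8})$. The cubic nonlinearity is therefore subcritical. The usual fixed point argument gives local well-posedness in $L^2$ and smoothing, with $\|v(t)\|_{H^m}\leq C_mt^{-m/8}d_0$ for $t\leq1$ when $d_0$ is small. Since $W''$ is bounded from below, $\|v\|$ grows at most exponentially, and the solution is global.

Finally we seek $\phi=\phi_1+\psi$ and $r=v(1)+U(\Theta_1)-U(\Theta_1+\psi)$. Condition \eqref{gauge} reads
\[
\cM_{\Theta_1}\psi=\Delta\phi_1+v(1)\,\p U(\Theta_1)+O\big(|\psi||v(1)|+|\psi|^2\big)\,,
\]
with a remainder that is a smooth function of $(\Theta_1,\psi,v(1))$. By Lemma~\ref{l:osc}, it is solved by contraction in a ball of radius $O(d_0)$ of the algebra $H^9$.
\end{proof}

\section{Resonances: proof of Proposition~\ref{p:res}}\label{s:res}

We use the following classical facts. The ring of integers of $\Q(\zeta)=\Q(\sqrt3)+i\,\Q(\sqrt3)$ is $\Gamma$. It has a single prime ideal above $2$, of norm $4$ and generated by $1+\sqrt3$, and a single one above $3$, whereas $13$ splits completely. By Kronecker's theorem, its elements of modulus $1$ are the powers of $\zeta$. Thus two elements with the same modulus that generate the same ideal differ by a power of $\zeta$. Since $1+\zeta$ is a unit, we also get $\Gamma\cap\Sigma=\Lambda$.

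\subsection{Counting differences}

Let $\fm(K)$ be the number of pairs $(k,k')\in\Lambda^2$ with $k-k'=K$. Then $\fm(0)=24$, and the Fourier coefficients of $U_0^2$ are $A^2\fm(K)$. The table lists $|K|^2$ and $\fm(K)$ according to the angle between $k$ and $k'$.
\[
\begin{array}{ll|cccccc}
\text{angle}&&30^\circ&60^\circ&90^\circ&120^\circ&150^\circ&180^\circ\\\hline
|k|=|k'|=1&|K|^2&2-\sqrt3&1&2&3&2+\sqrt3&4\\
&\fm&2&8&6&2&8&1\\\hline
|k|=|k'|=q&|K|^2&1&2+\sqrt3&4+2\sqrt3&6+3\sqrt3&7+4\sqrt3&8+4\sqrt3\\
&\fm&8&8&6&2&2&1\\\hline\hline
\text{angle}&&15^\circ&45^\circ&75^\circ&105^\circ&135^\circ&165^\circ\\\hline
|k|\neq|k'|&|K|^2&1&2&2+\sqrt3&4+\sqrt3&4+2\sqrt3&5+2\sqrt3\\
&\fm&8&6&8&2&6&2
\end{array}
\]
Lengths come from the law of cosines. When $|K|^2=x+y\sqrt3$, the norm of $K$ is $x^2-3y^2$. It equals $13$ for the values $4+\sqrt3$ and $5+2\sqrt3$, so that each of them is taken on one dihedral orbit of $24$ vectors. For the other values the norm is $1$, $4$, $9$ or $16$, and there is one orbit of $12$ vectors. Each entry of the first two blocks accounts for $24$ ordered pairs ($12$ for $180^\circ$), and each entry of the last block for $48$. Adding entries of equal length and dividing by the size of the orbit gives $\fm$.

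In particular each $K\in\Lambda$ has four representations with $|k|\neq|k'|$. Two distinct circles meet at most twice, so there is no other such representation with $k,k'\in\Sigma$. That is,
\begin{equation}\label{mixed}
k,k'\in\Sigma\,,\quad|k|\neq|k'|\,,\quad k-k'\in\Lambda\qquad\Longrightarrow\qquad k,k'\in\Lambda\,.
\end{equation}

For $k\in\Lambda$, on either circle, $\sum_{k'\in\Lambda}\fm(k-k')=24+53+64=141$. The coefficient of $W'(U_0)$ at $k$ is therefore $A(-\mu-8\alpha A+141A^2)=0$. This proves the first point.

\subsection{The Hessian}

Set $a=\alpha/A$. Then $\mu/\alpha^2=(141-8a)/a^2$, and \eqref{range} is equivalent to $51/4<a<141/4$. Moreover
\[
A^{-2}\,\widehat V(K)=\begin{cases}8a-69&\text{if }K=0\,,\\ w:=24-2a&\text{if }K\in\Lambda\,,\\3\,\fm(K)&\text{otherwise.}\end{cases}
\]
Along the three blocks of the table, the entries of $A^{-2}\bH$ are thus
\[
(6,w,18,6,w,3)\,,\qquad(w,w,18,6,6,3)\,,\qquad(w,18,w,6,18,6)\,.
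\]
For $-5\leq l\leq6$, the restrictions of $k\mapsto e^{il\arg k}$ to the two circles span an invariant plane. On this plane $A^{-2}\bH$ acts as $\left(\begin{smallmatrix}X&Z\\Z&Y\end{smallmatrix}\right)$. Each coefficient is the sum of the entries of one row of the corresponding block of $A^{-2}\bH$, weighted by the cosine of $l$ times the angle. With $a'=2a-18$, we find
\[
\begin{array}{c|ccc|c}
l&X&Y&Z&\text{eigenvalues}\\\hline
0&90&90&192-8a&282-8a,\ \ 8a-102\\
\pm2,\ 6&8a-102&8a-102&0&8a-102\\
\pm4&12a-90&12a-90&-4a-12&16a-78,\ \ 8a-102\\
\pm3&6a'&6a'&0&6a'\\
\pm1&(3+\sqrt3)a'&(3-\sqrt3)a'&-\sqrt6\,a'&0,\ \ 6a'\\
\pm5&(3-\sqrt3)a'&(3+\sqrt3)a'&-\sqrt6\,a'&0,\ \ 6a'
\end{array}
\]
Hence $\bH$ is positive semidefinite, with a kernel of dimension four. The coefficients of $V\,\p U_0=\p(W'(U_0))$ vanish on $\Lambda$, so this kernel contains the vectors $(n(k)\cdot\varphi)_k$. This proves the second point.

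\subsection{Modes outside the module}

Fix $k\in\Sigma\setminus\Lambda$, so that $k\notin\Gamma$. Call $K\neq0$ \emph{resonant} if $\widehat V(K)\neq0$ and $k+K\in\Sigma$. Such a $K$ appears in the first table. Note that $8a-69>\max(33,|w|)$.

Suppose first that $k\in\Q(\zeta)$. Then $k$ has negative valuation at some prime ideal $\fp$. Since $k\bar k\in\{1,q^2\}$ is a unit, $\bar k$ has positive valuation at $\fp$. In particular $\fp\neq\bar\fp$, so $\fp$ lies above neither $2$ nor $3$. If $K$ is resonant, the same reasoning applies to $k+K$ with the same $\fp$, hence $\fp$ divides $\overline K$. From the table, $K$ has norm $13$, $\overline K$ generates $\fp$, and $\widehat V(K)=6A^2$. The ratio $(5+2\sqrt3)/(4+\sqrt3)=(14+3\sqrt3)/13$ is not a unit, so all resonant $K$ have the same length. A circle centered at $k$ meets $\Sigma$ at most four times. The sum to be estimated is thus at most $24A^2<\widehat V(0)$.

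Suppose now that $k\notin\Q(\zeta)$. Since $|\widehat V(K)|\leq\max(18,|w|)A^2<\widehat V(0)$ for $K\neq0$, it is enough to show that at most one $K$ is resonant. Resonance implies $k\cdot K\in\Q(\sqrt3)$, so two independent resonant vectors would force $k\in\Q(\zeta)$. Two distinct resonant vectors would therefore give three points of $(k+\Gamma)\cap\Sigma$ on one line.

Let $\omega$ be a unit vector along this line. Measured from its point closest to the origin, the line meets the circles at abscissae $\pm s_1$ and $\pm s_2$, with $s_2^2-s_1^2=q^2-1=1+\sqrt3$. Whichever three of these points we have, both $K_\pm=(s_2\pm s_1)\omega$ are, up to sign, differences of two of them that lie on distinct circles. Thus $K_\pm\in\Gamma$ and $K_+\overline{K_-}=1+\sqrt3$. This element is prime, so one of $K_\pm$ is a unit. Its squared modulus is a positive unit of $\Z[\sqrt3]$, hence a power of $q^2$, and it lies between $(q-1)^2$ and $(q+1)^2$. It must be $1$ or $q^2$, so that this unit belongs to $\Lambda$. Then \eqref{mixed} gives $k\in\Gamma$, a contradiction. This proves the third point.\qed

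\end{document}
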